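\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{eg}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\on}{\operatorname}
\newcommand{\Fuk}{\on{Fuk}}
\newcommand{\Cat}{\mathsf{Cat}_\Lambda}
\newcommand{\fin}{\null\hfill$\triangle$}

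\title{Monoidal Fukaya categories of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a symmetric monoidal structure, with all higher coherences, on the extended Fukaya category of a K3 surface fibered by Lagrangian tori with 24 focus-focus singularities.
The tensor product is fiberwise addition and the unit is the zero section.
We first assemble the Floer complexes between iterated additions into an operad in DG-categories, then show that the singular fibers contribute to these complexes only in degrees two and higher, and finally deduce that a suboperad is equivalent to the commutative operad.
The result applies to every projective K3 surface with its Fubini--Study form.
Coefficients are in a Novikov field of characteristic two.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we construct a tensor product of Lagrangians in a K3 surface.
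It is given by addition along the fibers of a singular torus fibration, and we prove that it is associative, commutative and unital up to coherent homotopy.
Mirror symmetry predicts such a structure, as the counterpart of the tensor product of coherent sheaves.
Our construction does not use a mirror.

Consider a complex K3 surface $X$ with holomorphic symplectic form $\Omega$, and an elliptic fibration $\pi\colon X\to\bP^1$ with a section $O$ and 24 nodal fibers.
For the symplectic form $\omega\coloneqq\on{Re}\Omega$, this is a Lagrangian fibration with focus-focus singularities.
Write $X^-$ for $X$ with the opposite form, and let
\begin{align}
M\subset X^-\times X^-\times X
\end{align}
be the closure of the graph of fiberwise addition.

We work over the field $\Lambda$ of series $\sum a_iT^{\lambda_i}$ with $a_i\in\mathbb{F}_2$ and real exponents $\lambda_i\to\infty$.
Let $\Fuk(X)$ be the $\bZ$-graded Fukaya category, whose objects are the branes of Definition~\ref{def:brane}.
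Let $\Cat$ be the symmetric monoidal $\infty$-category obtained from small DG-categories over $\Lambda$ by inverting quasi-equivalences.

\begin{theo}
\label{main}
There is a DG-category $\cF(X)$, with the structure of a commutative algebra in $\Cat$, that has the following properties.
\begin{enumerate}
\item The branes span a full subcategory quasi-isomorphic to $\Fuk(X)$, and every object is isomorphic to a tensor product of branes.
\item The unit is $O$, and for any three branes we have
\begin{align}
H^*\hom(L_1\otimes L_2,L_3)\cong HF^{*+2}(M,L_1\times L_2\times L_3).
\end{align}
\item If the branes $S$ and $S'$ are Lagrangian sections of $\pi$, then $S\otimes S'$ is isomorphic to the fiberwise sum $S+S'$, suitably graded.
\end{enumerate}
In particular, the subcategory of the ordinary split-closed derived Fukaya category generated by Lagrangian sections is symmetric monoidal, and the sections are invertible in it.
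\end{theo}

In \S\ref{sec:addition}, we study $M$ and choose an almost complex structure for which it bounds no holomorphic discs.
In \S\ref{sec:def}, we define Floer complexes between iterated additions, and in \S\ref{sec:operad}, we show that they form an operad.
In \S\ref{sec:iso}, which is the core of the paper, we compute their cohomology in degrees $\leq0$.
We prove Theorem~\ref{main} in \S\ref{sec:monoidal}.
Finally, in \S\ref{sec:kahler}, we show that it covers all projective K3 surfaces.

\subsection{Towards weak monoidality}

Bottman--Poliakova \cite{BP} introduced the constrainahedra as a step towards strong homotopy duoids, which are meant to model weakly monoidal DG-categories.
They related these polytopes to the 2-associahedra, which govern functoriality for the Fukaya category \cite{AB}.
The tensor product of Lagrangians is where the two subjects meet, and there are two obstacles to constructing it.

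The first is to organize two compositions that satisfy the interchange law up to coherent homotopy.
In the polytopes just mentioned, lines collide, and the faces are fiber products.
We never let seams collide.
Instead we use the cubes of a Boardman--Vogt resolution, which is larger but has honest products at infinity.
We do not address the question in \cite{BP} of a model built from the constrainahedra themselves.

The second obstacle comes from the singular fibers.
The two ways of adding three points are composites of $M$ with itself, and they are not transverse at the nodes, so the geometric composition theorem does not supply an associator.
We show that the locus responsible for this has complex codimension at least two, and we convert that fact into a lower bound on Floer degrees.
As a result, the associator exists, it is unique up to a scalar, and the higher obstructions vanish.

\subsection{The scope of the theorem}

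We do not treat signs, which is why $\Lambda$ has characteristic two.
We use the hyperk\"ahler structure of $X$, so we do not cover arbitrary almost toric four-manifolds.
As in \cite{WW1,MWW,Sub}, we enlarge the Fukaya category by formal composites, because a fiberwise sum of embedded Lagrangians need not be embedded.
We do not prove that the branes split-generate $\cF(X)$.

\subsection{The history of the problem}

Subotic \cite{Sub} defined the fiberwise tensor product on the level of cohomology for fibrations without singular fibers, using the quilts of Wehrheim--Woodward \cite{WW1,WW2}.
Pascaleff \cite{Pas} proposed symplectic groupoids as a general source of monoidal Fukaya categories.
Chain-level functors for Lagrangian correspondences were constructed by Ma'u--Wehrheim--Woodward \cite{MWW} and Fukaya \cite{Fu}.
The closest earlier work is by Abouzaid--Bottman--Niu \cite{ABN}.
They proved that the addition graph of a focus-focus fibration is immersed, with the aim of constructing a symmetric monoidal structure.
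Theorem~\ref{main} achieves this aim for K3 surfaces.
Where homological mirror symmetry is known \cite{Sei2,HK}, one can also transport a tensor product from the mirror in characteristic zero, but this does not by itself relate it to $M$.

We borrow several ideas.
The choice of a generic phase in \S\ref{sec:addition} is due to Solomon--Verbitsky \cite{SV}.
Foams were considered by Khovanov--Rozansky; see \cite[\S1]{WW2}.
The algebra in \S\ref{sec:operad} comes from \cite{BV,May}, and operadic rectification was used in Floer theory by Abouzaid--Groman--Varolgunes \cite{AGV}.
The estimate of a Morse index by a Levi form is that of Andreotti--Frankel \cite{AF}.

\section{The addition correspondence}
\label{sec:addition}

\subsection{The local model}

Let $X^\circ$ be the complement of the 24 nodes.
It is a commutative group over $\bP^1$, with singular fibers $\bC^*$.
Its action on itself and its inversion extend holomorphically to $X$.
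The following lemma is the holomorphic case of the theorem of \cite{ABN}.

\begin{lem}
\label{immersed}
$M$ is the image of a holomorphic Lagrangian immersion of a compact connected threefold $\widetilde M$.
Its only self-intersections are transverse double points at $(\nu,\nu,\nu)$, for $\nu$ a node.
No point of $M$ has exactly one coordinate equal to a node.
\end{lem}

\begin{proof}
Where one coordinate lies in $X^\circ$, the equation $a+b=c$ exhibits $M$ as a graph over the manifold $X^\circ\times_{\bP^1}X$.
If two coordinates lie in $X^\circ$, then so does the third.

Near a nodal fiber, $X$ is the Tate curve with fibers $\bC^*/q^\bZ$, and $x=z$, $y=q/z$ are coordinates at the node.
The graph of addition is given by $x_3=q^jx_1x_2$ with $j\in\bZ$.
All six coordinates can be small only if $j=0$ or $j=-1$.
So near $(\nu,\nu,\nu)$, the closure has two branches:
\begin{align}
\{x_3=x_1x_2,\ y_1=x_2y_3,\ y_2=x_1y_3\},
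\qquad
\{y_3=y_1y_2,\ x_1=y_2x_3,\ x_2=y_1x_3\}.
\end{align}
They are smooth and transverse.
Over the regular values, $M$ is connected, and it is Lagrangian because locally $\Omega=dq'\wedge dw$ for a base coordinate $q'$ and an additive fiber coordinate $w$.
\end{proof}

Since $X$ is simply connected and $c_1(X)=0$, there is a notion of graded Lagrangian in $X$.
The bundle of complex lines in $TX$ is simply connected, so it lifts to the graded Lagrangian Grassmannian.
Fix a lift.
Complex Lagrangian Grassmannians are simply connected, so by taking products we obtain a \emph{standard grading} on every complex Lagrangian in a product of copies of $X$ and $X^-$.
We use it for $O$, for $M$ and for the diagonal $\Delta$.

\begin{defi}
\label{def:brane}
A \emph{brane} is a closed embedded graded Lagrangian $L\subset X$, with an $\omega$-tame almost complex structure $J_L$ that admits no nonconstant spheres and no nonconstant discs on $L$.
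The category $\Fuk(X)$ is defined by counting polygons, with almost complex structure equal to $J_L$ along the boundary component labeled by $L$.
\fin
\end{defi}

\noindent
This is the usual Fukaya category of a K3 surface, and a generic $J_L$ has the required property \cite[\S8]{Sei2}, \cite{SS}.

\subsection{Expressions}

We now fix notation for iterated additions.

\begin{defi}
An \emph{expression} of arity $n\geq0$ is a planar rooted tree with at least one vertex and with $n$ leaves, numbered in any order.
Each vertex $v$ has a label $L_v$, which is $M$ if $v$ has two inputs, $\Delta$ if it has one, and a brane if it has none.
An expression is \emph{structural} if all its labels are $M$, $\Delta$ or $O$.

For expressions $A,B$ of the same arity, the graph $\Gamma(A,B)$ is obtained by joining their roots into a \emph{root edge} and their equally numbered leaves into \emph{leaf edges}.
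Edges are oriented towards the root in $A$ and away from it in $B$.
\fin
\end{defi}

\noindent
The graph $\Gamma=\Gamma(A,B)$ is connected, with first Betti number $n$.
We denote its set of edges by $E$.
We regard $L_v$ as an immersed Lagrangian in a product with a factor $X^-$ for each incoming edge and a factor $X$ for each outgoing edge.
Points and paths on $M$ always come with lifts to $\widetilde M$.

\begin{eg}
For $A=M(M(1,2),3)$ and $B=M(1,M(2,3))$, the graph $\Gamma$ is the 1-skeleton of a tetrahedron.
The associator will be a class in its Floer cohomology.
\fin
\end{eg}

Let $P(\Gamma)$ be the space of tuples consisting of a point of $L_v$ for each vertex, and a $C^1$ path $\gamma_k\colon[0,1]\to X$ for each edge, whose endpoints are the corresponding coordinates of these points.
Let $Z\subset P(\Gamma)$ be the locus where all paths are constant.
If $A$ and $B$ are structural, then
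\begin{align}
\alpha(\xi)\coloneqq\sum_{k\in E}\int_0^1\Omega(\xi_k,\dot\gamma_k)\,dt
\end{align}
is a closed complex 1-form on $P(\Gamma)$.

\subsection{A generic phase}

By Yau's theorem, $X$ has a hyperk\"ahler metric with complex structures $J_\theta$ whose K\"ahler forms are $\on{Re}(e^{-i\theta}\Omega)$.
On a $J_\theta$-complex line, $\Omega$ is $e^{i\theta}$ times the area form.
In particular, $\omega$ tames $J_\theta$ for $|\theta|<\pi/2$.
On $X^-$ we use $-J_\theta$.

\begin{lem}
\label{phase}
Let $\Gamma$ range over the graphs of pairs of structural expressions.
\begin{enumerate}
\item On a neighborhood $\cU$ of $Z$, the form $\alpha$ has a primitive that vanishes on $Z$.
\item For all but countably many $\theta$, the following $J_\theta$-holomorphic maps of finite area are constant: spheres, half-planes with boundary on $O$, $\Delta$ or $M$, and tuples of strips given by paths $\bR\to P(\Gamma)$.
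\end{enumerate}
\end{lem}

\begin{proof}
Replacing short paths by geodesics retracts a neighborhood of $Z$ onto a neighborhood of $Z$ in the manifold $\prod_vL_v$.
There $Z$ is a compact analytic subset, so it is triangulable and is a deformation retract of a smaller neighborhood.
Since $\alpha$ vanishes at every point of $Z$, this proves (1).

A nonconstant map in (2) has a nonzero $\Omega$-period of argument $\theta$.
It suffices to confine these periods to a countable set independent of $\theta$.
A half-plane extends continuously to a disc, possibly with a corner at a double point.
So the periods of spheres and half-planes are periods of absolute or relative homology classes.
For a path of finite area, the mean value inequality shows that it approaches $Z$ at both ends.
By (1), its period is the integral of $\alpha$ over a compact path with endpoints in $Z$.
This depends only on the homotopy class relative to $Z$.
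There are countably many such classes, and countably many $\Gamma$.
\end{proof}

\noindent
We fix such a $\theta$ with $|\theta|<\pi/2$, and make $O$ into a brane using $J_\theta$.
The almost complex structure \emph{attached} to a label is $J_L$ for a brane, and $J_\theta$ on each factor for $M$ and $\Delta$.

\section{Main definition}
\label{sec:def}

In this section, we define a Floer complex for each pair of expressions, and the domains that give operations between these complexes.

\subsection{Floer complexes}

A \emph{Floer datum} for $(A,B)$ consists of a Hamiltonian $H_k$ and a tame almost complex structure $J_k$ for each edge, both depending on $t\in[0,1]$.
At an endpoint, $J_k$ must be the structure attached to the label of the vertex.
A \emph{generator} is a point of $P(\Gamma)$ whose paths are Hamiltonian chords.
A \emph{trajectory} is a path in $P(\Gamma)$ between generators, whose components $u_k\colon\bR\times[0,1]\to X$ solve Floer's equation.

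Fold each strip along its middle line.
We obtain the ordinary Floer equation for the pair
\begin{align}
\label{fold}
\bL\coloneqq\prod_vL_v,\qquad\Delta^E\qquad\text{in }(X\times X^-)^E.
\end{align}
Let $\mu(x)$ be the Maslov degree of a nondegenerate generator for this pair.
Signs are chosen so that, for two copies of $\Delta^E$ and small autonomous Hamiltonians, $\mu$ is the Morse index of $\sum H_k$.
We set
\begin{align}
\label{degree}
\deg x\coloneqq\mu(x)-2|E|+n+1.
\end{align}
For a pair of branes this is the usual degree, as one sees on two transverse complex lines.

\begin{lem}
\label{regular}
For generic Hamiltonians, the generators are nondegenerate and no chord ends at a node.
For any such Hamiltonians and generic $(J_k)$, all trajectories are regular and no $J_k(t)$ admits a nonconstant sphere.
\end{lem}

\begin{proof}
Varying $H_k$ moves the graph of its flow in all normal directions, which gives the first claim.
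Simple spheres have expected dimension $-2$, so they do not occur in a generic path of almost complex structures.

For regularity, the issue is that some components of a trajectory $u$ may be \emph{stationary}, meaning $\partial_su_k\equiv0$; compare \cite{WW3}.
Let $\eta$ annihilate the image of the universal linearized operator.
On a nonstationary component, regular points are dense, and varying $J_k$ gives $\eta_k=0$ as in \cite{FHS}.

Consider a vertex with edges of both kinds.
A component that is constant along a boundary interval is stationary, by unique continuation.
So the label is not $\Delta$, and must be $M$.
A stationary edge takes its boundary value in $X^\circ$, and two such values determine the third.
So exactly one edge $k$ at this vertex is stationary.
For a dense set of $s$, the other two boundary values are not nodes, and then $TM$ surjects onto the $k$-th factor.
The adjoint boundary condition therefore forces $\eta_k=0$ along this boundary line.

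Thus $\eta$ is supported on the stationary edges, and vanishes at every vertex that meets a nonstationary edge.
Hence it also lies in the cokernel for the constant trajectory at a limit of $u$.
That operator is invertible, so $\eta=0$.
\end{proof}

We call such a datum \emph{regular}.
It defines a graded complex $CF(A,B)$ over $\Lambda$, in which rigid trajectories are weighted by $T$ to the power of their energy.
No bubbles exist, so $d^2=0$.

\subsection{Diagrams and foams}

Write $V(A)$ for the set of vertices of $A$.

\begin{defi}
A \emph{diagram} with inputs $(A_1,B_1),\ldots,(A_r,B_r)$ and output $(A_0,B_0)$ is a label-preserving bijection
\begin{align}
V(A_0)\sqcup V(B_1)\sqcup\cdots\sqcup V(B_r)\longrightarrow V(B_0)\sqcup V(A_1)\sqcup\cdots\sqcup V(A_r).
\end{align}
We require that, for some ordering of the inputs, each vertex of $B_i$ with $i\geq1$ is sent to $B_0$ or to a later input.
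Diagrams form a colored operad under concatenation of bijections.
We let $\sD$ be the suboperad generated by the following diagrams, in which each vertex is matched with its other occurrence:
\begin{itemize}
\item {\sc (Vertical)} $(A,B),(B,C)\mapsto(A,C)$.
\item {\sc (Unit)} No inputs, and output $(A,A)$.
\item {\sc (Horizontal)} $(A,B),(A',B')\mapsto(A\circ_iA',B\circ_iB')$, where $\circ_i$ grafts onto the $i$-th leaf.
\item {\sc (Renumbering)} $(A,B)\mapsto(A\sigma,B\sigma)$, for a permutation $\sigma$ of the leaves.\fin
\end{itemize}
\end{defi}

An algebra over $\sD$ in complexes is in particular an operad in DG-categories, without an identity operation.
Indeed, the two sides of each axiom, including the interchange law, are the same diagram.

A diagram determines a \emph{foam}, as follows.
Each matched pair of vertices gives a copy of $\bR$, called a \emph{seam}, with one \emph{side} for each half-edge at the vertex.
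Each edge of a graph $\Gamma_j=\Gamma(A_j,B_j)$ joins two ends of sides, and we call it a \emph{corner}.
Sides and corners alternate in cycles.
We fill each cycle with a \emph{patch}, which is a disc with a boundary puncture at each corner.
The foam has an end $[0,\infty)\times\Gamma_j$ for each input, and an end $(-\infty,0]\times\Gamma_0$.

For the generators, all patches are strips, with these exceptions: {\sc (Vertical)} has $n+1$ triangles, {\sc (Unit)} has $n+1$ once-punctured discs, and {\sc (Horizontal)} has one quadrilateral.
In each case, the orientations of the corners extend over the patches.

\begin{lem}
\label{discs}
Composition in $\sD$ corresponds to gluing foams along their ends.
The group $\Sigma_r$ acts freely on the set of operations of $\sD$ with $r$ inputs.
\end{lem}

\begin{proof}
Consider a space obtained by gluing foams of generators along a tree.
We claim that its patches are discs, that distinct edges of $A_0$ lie in distinct patches, and that the same holds for $B_0$.
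Here the root and leaf edges count as edges of both.
The claim is clear for {\sc (Unit)} and for a cylinder, and {\sc (Renumbering)} does not affect it.

Otherwise, two smaller foams are glued into a binary generator.
The horizontal generator joins one patch of the first to one patch of the second, and prolongs the others.
The vertical generator joins one patch of the first to one patch of the second for each edge of $B$, and by induction no patch is used twice.
The claim follows in both cases.
A foam whose patches are discs is determined by its diagram, which proves the first statement.

Expressions have at least one vertex, so each input is joined by a seam to the output or to an earlier input.
A permutation preserving the diagram therefore fixes the inputs one after another.
\end{proof}

\begin{defi}
A \emph{conformal foam} is a foam with a complex structure on each patch, and with holomorphic coordinates on the ends as above.
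In addition, each seam labeled by $M$ or $\Delta$ has a metric, and each of its sides has a germ of conformal product collar.
These must agree with the coordinates on the ends.
\fin
\end{defi}

\noindent
We glue two conformal foams by deleting an output end and a matching input end, and inserting a \emph{neck} $[0,\ell]\times\Gamma$.
Gluing is associative.

\begin{lem}
\label{extend}
Every diagram in $\sD$ is realized by a conformal foam.
A smooth family of such realizations, given near the boundary of a cube, extends over the cube after shrinking the neighborhood.
\end{lem}

\begin{proof}
The structure group of the family consists of the diffeomorphisms of the foam that are the identity on the ends.
It fibers over a product of diffeomorphism groups of intervals, which is convex.
By uniqueness of collars, the fiber is weakly equivalent to a product of groups of compactly supported diffeomorphisms of open discs.
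These are contractible by Smale's theorem, so the underlying family of foams is trivial.
Now choose or extend, in this order, the metrics on the seams, the collars, and the complex structures away from the collars and ends.
Each is a contractible choice; compare \cite[\S2]{MWW}.
\end{proof}

\subsection{Pseudoholomorphic foams}
\label{ss:analysis}

A \emph{perturbation datum} consists of a Hamiltonian-valued 1-form $K$ and a domain-dependent tame $J$ on each patch.
On the ends, it equals $(H_k\,dt,J_k)$.
Along a seam, $K$ vanishes on tangent vectors and $J$ is the structure attached to the label.
A \emph{solution} is a map from each patch to $X$ with $(du-X_K)^{0,1}=0$, whose values along each seam lift to its label, and which converges to generators $x_0,\ldots,x_r$.
Its energy is $\on{En}(u)\coloneqq\int u^*\omega-d(K(u))$.

Near a seam, the collars fold the adjacent patches into one map with boundary on the label.
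Each end folds into one strip-like end, as in \eqref{fold}.
So near every point and on every end, we have Floer's equation with a Lagrangian boundary condition that has at worst clean self-intersections.
We use the following standard facts, whose proofs are local in this sense.
See \cite[\S\S8--9]{Sei1}, \cite{AJ} for immersed boundary conditions, and \cite{WW2,MWW} for seams.
\begin{itemize}
\item {\sc (Fredholm)} The linearized operator $D_u$ is Fredholm. The geometric energy differs from $\on{En}(u)$ by the integral of the curvature of $K$.
\item {\sc (Compactness)} Solutions of bounded energy subconverge to a solution on the limiting, possibly broken, foam, together with trajectories, sphere bubbles, and half-plane bubbles at the seams.
\item {\sc (Gluing)} A once-broken configuration of rigid regular pieces is the limit of exactly one end of the corresponding one-dimensional moduli space.
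\end{itemize}

\begin{lem}
\label{index}
For a diagram in $\sD$, we have $\on{ind}D_u=\deg x_0-\sum_{j\geq1}\deg x_j$.
\end{lem}

\begin{proof}
When the linearized problem is deformed through graded linear data, both sides change by the same spectral flow.
Patches and seams are contractible.
So we may assume that each patch carries the trivial bundle $\bC^2$, and that each seam condition is a product of complex lines with the standard grading, transverse at the corners.
Then $\mu=2|E|$, so an end of arity $n$ has degree $n+1$.
The operator splits over the patches, and a patch with $c$ corners has index $2-c$.
For the four generators, both sides are therefore equal to $-(n+1)$, $n+1$, $-2$ and $0$ respectively.
Both sides are additive under gluing.
\end{proof}

\section{Floer complexes form an operad}
\label{sec:operad}

We first let a resolution of $\sD$ act on the Floer complexes, and then make the action strict.

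Consider rooted trees $\tau$ with numbered leaves and at least one vertex, whose vertices carry composable operations of $\sD$.
Identity operations are allowed.
Write $I(\tau)$ for the set of internal edges.
For $i\in I(\tau)$, write $\tau/i$ for the contracted tree, and $\tau'_i,\tau''_i$ for the trees obtained by cutting at $i$.
By Lemma~\ref{discs}, these trees have no automorphisms, even if we forget the numbering of the leaves.

\begin{prop}
\label{master}
There are maps $\Phi_\tau\colon\bigotimes_jCF(A_j,B_j)\to CF(A_0,B_0)$ of degree $-|I(\tau)|$, equivariant under renumbering the leaves of $\tau$, such that
\begin{align}
\label{eq:master}
d\Phi_\tau+\Phi_\tau d=\sum_{i\in I(\tau)}\bigl(\Phi_{\tau/i}+\Phi_{\tau'_i}\circ\Phi_{\tau''_i}\bigr).
\end{align}
\end{prop}

\begin{proof}
We construct families $\cS_\tau$ over $[0,\infty)^{I(\tau)}$ of conformal foams with perturbation data, realizing the composite diagram of $\tau$.
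They will satisfy two conditions.
\begin{itemize}
\item {\sc (Contraction)} For $\ell_i$ small, the foam is that of $\cS_{\tau/i}$. For $\ell_i=0$, so is the perturbation datum.
\item {\sc (Cutting)} For $\ell_i$ large, the foam is glued from $\cS_{\tau'_i}$ and $\cS_{\tau''_i}$ with a neck of length $\ell_i$. The perturbation datum is the Floer datum on this neck. Elsewhere it extends smoothly to $\ell_i=\infty$, where it equals the data of the two pieces.
\end{itemize}
We use induction on $|I(\tau)|$, treating one tree in each renumbering orbit.
Near the boundary of $[0,\infty]^{I(\tau)}$, the foams are prescribed.
Where two prescriptions overlap, both come from performing the two contractions or cuts, so they agree.
Lemma~\ref{extend} extends the family.

Perturbation data form a contractible choice, so they extend too.
As in \cite[(9i)--(9k)]{Sei1}, we perturb them over the interior of the cube, away from the ends and long necks, by terms that decay at the boundary.
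Varying $K$ kills a cokernel element on an open subset of each patch, and hence everywhere.
So all parametrized moduli spaces are regular for a generic choice.
Solutions in a moduli space of dimension $\delta$, together with a point $z$ and a simple $J_z$-sphere through $u(z)$, form a space of dimension $\delta-2$.
For generic $J$ it is empty when $\delta\leq1$.

Let $\Phi_\tau$ count rigid solutions with weights $T^{\on{En}(u)}$.
The curvature integral is bounded over the whole family, so {\sc (Compactness)} applies below any energy bound.
Consider a limit of solutions in a moduli space of dimension $\delta\leq1$.
There are no bubbles at seams, by Lemma~\ref{phase} and Definition~\ref{def:brane}, and none on trajectories, by Lemma~\ref{regular}.
Spheres do not change the index.
So $\delta$ is the sum of the dimensions for the pieces, the number of broken necks, and the indices of the trajectories.
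All these terms are nonnegative.
Each piece therefore has dimension at most one, and there are no spheres.

For $\delta=0$, this gives finiteness below each energy bound.
For $\delta=1$, the boundary consists of rigid solutions with $\ell_i=0$, rigid pairs with one broken neck, and rigid solutions with one trajectory attached.
Now {\sc (Gluing)} gives \eqref{eq:master}, and Lemma~\ref{index} gives the degree.
\end{proof}

\begin{rem}
\label{invariance}
The same argument for families over an interval shows that the map on $HF$ defined by a conformal foam depends only on its diagram, and that gluing corresponds to composition.
In particular, cylinders give continuation isomorphisms between different Floer data, compatible with all these maps.
This also holds if the edges of $\Gamma$ are given lengths other than 1.
\fin
\end{rem}

\begin{theo}
\label{operad}
There is an operad $\cE$ in DG-categories, without an identity operation, such that:
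\begin{enumerate}
\item The objects of $\cE(n)$ are the expressions of arity $n$, and they are composed by grafting.
\item $H^*\cE(A,B)=HF^*(A,B)$, with the operations defined by foams.
\item The full subcategory of $\cE(0)$ on the branes is quasi-isomorphic to $\Fuk(X)$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\sW$ be the free operad over $\Lambda$ on the trees $\tau$, with the differential on the right of \eqref{eq:master}.
Then $CF$ is a $\sW$-algebra.
Let $\sD^+$ be the linearization of $\sD$ with new identity operations adjoined.
Define $\sW\to\sD^+$ by sending one-vertex trees to their labels and other trees to zero.

Apart from the identities, $\sW$ is a direct sum over the operations of $\sD$.
Each summand is the cellular chain complex of the space of trees with that composite and with edge lengths in $[0,\infty]$.
Shrinking the edges contracts this space.
Since the symmetric groups act freely, the map of free algebras $\sW(Y)\to\sD^+(Y)$ is a quasi-isomorphism for every collection of complexes $Y$.
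The two-sided bar construction, totalized with direct sums, therefore gives quasi-isomorphisms of $\sW$-algebras
\begin{align}
\label{bar}
CF\longleftarrow\on{Bar}(\sW,\sW,CF)\longrightarrow\on{Bar}(\sD^+,\sW,CF).
\end{align}
The old identity operations act on the last algebra by idempotents.
They induce the identity on cohomology, by Remark~\ref{invariance}.
Their images form a quasi-isomorphic subalgebra $\cE$, which is a $\sD$-algebra.
This proves (1) and (2).

For (3), we make some of the choices first.
Consider the trees whose vertices carry iterated vertical compositions of at least two pairs of branes.
This class is closed under contraction and cutting, and its foams are discs.
Let $\cR^{d+1}$ be the moduli space of discs with $d+1$ boundary punctures, with consistent strip-like ends and perturbation data.
It is contractible.
So for trees with $d$ leaves, we can inductively choose maps $[0,\infty)^{I(\tau)}\to\cR^{d+1}$ along which the universal family pulls back to families satisfying {\sc (Contraction)} and {\sc (Cutting)}.
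For generic universal data, these pullbacks are regular too, and we take them as $\cS_\tau$.

These cubes form the cubical subdivision of the associahedron.
Our maps assemble into a map from the associahedron to $\overline\cR^{d+1}$, which on each facet is a product of earlier maps.
By induction, it has degree one modulo two.
By regularity, the modulus of each rigid polygon is a regular value and avoids the images of the smaller cubes.
So the sum of $\Phi_\tau$ over binary trees is the Fukaya operation $\mu^d$.
In $\sD^+$, this sum is vertical composition for $d=2$, and zero for $d>2$.
Hence \eqref{bar} restricts to quasi-isomorphisms of $A_\infty$-categories.
\end{proof}

\begin{lem}
\label{erase}
The functor $\Delta(-)\colon\cE(0)\to\cE(0)$ is a quasi-equivalence, and $\Delta(A)\cong A$ for every $A$.
\end{lem}

\begin{proof}
Adding a vertex $\Delta$ at the root of $A$ or $B$ subdivides the root edge of $\Gamma(A,B)$.
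Choose Floer and perturbation data that are smooth across the corresponding seams.
Solutions are then smooth across these seams, so we may erase them.
What remains is a foam for the original expressions, with longer root edges.
By Remark~\ref{invariance}, this identifies $HF(\Delta(A),B)$, $HF(A,\Delta(B))$ and $HF(\Delta(A),\Delta(B))$ with $HF(A,B)$, compatibly with vertical composition and units.
So $\Delta(A)\cong A$.
The foam defining $\Delta(-)$ on morphisms becomes a cylinder, so it induces an isomorphism.
\end{proof}

\section{Structural expressions are isomorphic}
\label{sec:iso}

In this section, $A$ and $B$ are structural expressions of arity $n$.
We compute $HF^{\leq0}(A,B)$ by perturbing in three stages.

Choose a Morse function $h\geq0$ on $\bP^1$ with two critical points $b_{\min}$ and $b_{\max}$, both regular values of $\pi$, and with $h(b_{\min})=0$.
We arrange that $h$ is harmonic near the singular values.
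Let $H^1$ be $\epsilon_1h\circ\pi$ on the root edge, and zero on the other edges.
Its flow is fiberwise translation by $\epsilon_1dh$, and it is holomorphic near the singular fibers.

All chords of a generator for $H^1$ lie in a single fiber.
If none is a node, then both ends of the root chord equal the sum of the values on the leaf edges.
For small $\epsilon_1$, this happens only over $b_{\min}$ and $b_{\max}$.
So the set of generators is
\begin{align}
Z_{\min}\sqcup Z_{\max}\sqcup Z_{\mathrm{sing}}.
\end{align}
Here $Z_{\min}$ and $Z_{\max}$ are $2n$-dimensional tori, parametrized by the leaf edges and cleanly cut out.
The compact set $Z_{\mathrm{sing}}$ consists of the generators with at least one chord at a node.

Let $p$ be the point of $O$ over $b_{\min}$.
Choose $f\colon X\to\bR$, vanishing near the singular fibers, that restricts to a Morse function with four critical points on each of the fibers over $b_{\min}$ and $b_{\max}$.
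We require that its minimum on the first is at $p$, and that $f(p)=0$ and $df(p)=0$.
Let $H^2$ be obtained from $H^1$ by putting $\epsilon_2f$ on each leaf edge, where $0<\epsilon_2\ll\epsilon_1$.
Each torus then splits into $4^n$ nondegenerate generators.
One of them, which we call $x_p$, has all chords constant at $p$.

It remains to perturb near $Z_{\mathrm{sing}}$, which is in general degenerate.
We begin with a dimension count.
Record a generator by the initial points of its chords.

\begin{lem}
\label{dimension}
Over each singular value, the image of $Z_{\mathrm{sing}}$ in $X^E$ is contained in a finite union of algebraic varieties of complex dimension at most $n-1$.
\end{lem}

\begin{proof}
Fix the nonempty subgraph $N\subset\Gamma$ spanned by the edges whose chord is the node.
It has no univalent vertex: this is clear at the labels $O$ and $\Delta$, and it is Lemma~\ref{immersed} at the label $M$.
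So $\chi(N)\leq0$.

The other edges take values in $\bC^*$.
At each vertex outside $N$, the product of the incoming values equals the product of the outgoing values, up to the fixed translation on the root edge.
The solutions, if there are any, form a torsor over $H_1(\Gamma/N;\bC^*)$, where all of $N$ is collapsed to one point.
Its dimension is
\begin{align}
b_1(\Gamma/N)=\chi(N)-\chi(\Gamma)=\chi(N)+n-1\leq n-1.
\end{align}
\end{proof}

\begin{defi}
A regular Floer datum is \emph{adapted} if its Hamiltonians agree with $H^2$ away from the singular fibers, its only generator of degree $\leq0$ is $x_p$, which has degree $0$, and its generators of degree $1$ all come from $Z_{\min}$.
\fin
\end{defi}

\begin{lem}
\label{adapted}
There are adapted data arbitrarily $C^\infty$-close to $(H^2,J_\theta)$.
\end{lem}

\begin{proof}
We compute degrees with generating functions.
Suppose that two complex Lagrangians in $(X\times X^-)^E$ meet at a point.
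In suitable holomorphic Darboux coordinates, the second is the zero section of $T^*\bC^{2|E|}$ and the first is the graph of $dW$, with $W$ holomorphic.
Perturb the second by a Hamiltonian $\epsilon G$.
The nearby intersections are the critical points of a function
\begin{align}
\label{generating}
\epsilon G+O(\epsilon^2)-\on{Re}W
\end{align}
on the zero section, where the error is measured in $C^2$.
The graphs of $t\,dW$ are complex, so for the standard gradings, $\mu$ is the Morse index of \eqref{generating}.

Over the regular values of $\pi$, the pair \eqref{fold} meets cleanly along $Z$, which has complex dimension $n+1$ there.
So $\on{Re}W$ has normal index $2|E|-n-1$.
By \eqref{degree}, a generator coming from one of the two tori has degree equal to the index of $h$ plus the indices of $f$ on the $n$ leaf edges.
It remains to arrange that all generators near $Z_{\mathrm{sing}}$ have degree at least 2.

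Fix a singular fiber $F=\{q=0\}$, and choose generic smooth points $p_k\in F$ for $k\in E$.
By Lemma~\ref{dimension}, no point of $Z_{\mathrm{sing}}$ has $n$ of its coordinates equal to the corresponding $p_k$.
By compactness, there are closed neighborhoods $U_k$ of $p_k$ such that every point of $Z_{\mathrm{sing}}$ has at most $n-1$ coordinates in the corresponding $U_k$.

Remove a local holomorphic section through $p_k$ from a neighborhood of $F$.
The Weierstrass equation embeds the complement in $\bC^3$, so the complement carries a strictly plurisubharmonic function.
Cut this function off near the section, and add a large multiple of $|q|^2$.
Let $g_k$ be the negative of the result, cut off away from $F$.
Its Levi form is negative definite along $F\setminus U_k$, and has a negative direction at every point of $F$.
Set $G\coloneqq\sum_kg_k$ on $X^E$.
At each point of $Z_{\mathrm{sing}}$ in this fiber, the Levi form of $G$ is negative definite on a complex subspace $V$ with
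\begin{align}
\dim_\bC V\geq2|E|-(n-1).
\end{align}

Now precompose the flow on each edge $k$ with the flow of $\epsilon_3g_k$.
Near $Z_{\mathrm{sing}}$, the product of the graphs of the flows of $H^2$ is a complex Lagrangian.
It has the standard grading, because it is isotopic to $\Delta^E$ through complex Lagrangians.
So \eqref{generating} applies, with $\epsilon=\epsilon_3$, in finitely many charts covering $Z_{\mathrm{sing}}$.

The Levi form of $\on{Re}W$ vanishes.
Hence for small $\epsilon_3$, the Hessian $Q$ of \eqref{generating} satisfies $Q(v)+Q(iv)<0$ for nonzero $v\in V$.
If $Q\geq0$ on a real subspace $V'\subset V$, then $V'\cap iV'=0$.
So $Q$ has at least $\dim_\bC V$ negative eigenvalues.
This persists under a final small perturbation near the singular fibers, which makes the datum regular by Lemma~\ref{regular}.
The resulting generators have
\begin{align}
\deg\geq\bigl(2|E|-n+1\bigr)-2|E|+n+1=2.
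\end{align}
\end{proof}

Next, we show that $x_p$ is a cocycle.
We write $\on{val}$ for the smallest exponent of $T$ occurring in a cochain.

\begin{lem}
\label{closed}
For every adapted datum, $dx_p=0$.
\end{lem}

\begin{proof}
Fix $R>0$.
We first find an adapted datum with $\on{val}(dx_p)>R$.

If a datum is close enough to $(0,J_\theta)$, then every trajectory of energy at most $R$ stays in the neighborhood $\cU$ of Lemma~\ref{phase}.
Otherwise we could translate and pass to a limit.
No bubbles exist, so the limit would be an unperturbed $J_\theta$-holomorphic path of finite area that leaves $\cU$, contrary to Lemma~\ref{phase}(2).
Fix $\epsilon_1$ small enough for this to apply.

By Lemma~\ref{phase}(1), the energy of a trajectory in $\cU$ is the difference between the values of an action function at its limits.
For $H^1$, this function is constant on $Z_{\min}$.
Now let the adapted datum tend to $(H^1,J_\theta)$.
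The trajectories of energy at most $R$ that contribute to $dx_p$ have both limits near $Z_{\min}$, so their energies tend to zero.
They therefore stay uniformly close to the set of generators of $H^1$, and hence to its isolated component $Z_{\min}$.

These are the trajectories counted by the local Floer complex of the clean intersection $Z_{\min}$.
By Po\'zniak's theorem \cite{Poz}, its cohomology is $H^*(Z_{\min};\mathbb{F}_2)$, which has dimension $4^n$.
The complex has $4^n$ generators, so its differential vanishes.
Local trajectories with the same limits have the same energy, so their contributions cancel.
Thus $\on{val}(dx_p)>R$.

Now fix any adapted datum, with generator $x_p'$.
Let $c$ be the continuation map from the datum just constructed to the fixed one.
Let $c'$ be the reverse map, and let $\mathfrak h$ be a homotopy from $c'c$ to the identity.
These maps lower $\on{val}$ by at most a constant $C$.
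It depends only on a $C^0$ bound for the Hamiltonians, so it is independent of $R$.
Write $cx_p=\lambda x'_p$ and $c'x_p'=\lambda'x_p$.
There are no generators of degree $-1$, so
\begin{align}
\lambda\lambda'x_p=x_p+\mathfrak h\,dx_p.
\end{align}
For $R>C$, this gives $\on{val}(\lambda\lambda')=0$, and so $\on{val}\lambda\leq C$.
From $\lambda\,dx'_p=c\,dx_p$ we get $\on{val}(dx_p')\geq R-2C$.
Since $R$ is arbitrary, $dx'_p=0$.
\end{proof}

\begin{lem}
\label{product}
For structural expressions $A,B,C$ of the same arity, the composition
\begin{align}
HF^0(A,B)\otimes HF^0(B,C)\to HF^0(A,C)
\end{align}
is nonzero.
\end{lem}

\begin{proof}
On each of the $n+1$ triangles of the vertical foam, choose a closed 1-form $\beta$ that vanishes along the boundary, equals $dt$ on the inputs, and equals $2\,dt$ on the output.
Put $K=H^2_k\beta$ on the triangle of the root or leaf edge $k$.
Put $K=0$ on the other patches, and $J=J_\theta$ everywhere.
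We take $\epsilon_1$ and $\epsilon_2$ small enough that the previous lemmas also apply to $2H^2$.

This model datum has zero curvature, and the constant map to $p$ is a solution of energy zero.
An element of the kernel of its linearization solves the same equation for the tangent spaces of the labels and the Hessians of the Hamiltonians.
By Stokes' theorem, it has zero geometric energy.
It is therefore independent of $s$ on the ends, and so vanishes.
The index is zero by Lemma~\ref{index}, so the constant solution is regular and rigid.

Take regular data converging to the model, with adapted Floer data on the ends.
Consider solutions with all three limits at $x_p$ and with $\on{En}(u)=0$.
Their geometric energies tend to zero, so $du-X_K\to0$ uniformly.
On each end, they thus stay close to the set of generators of the model.
Since $x_p$ is isolated in this set, they converge uniformly to $p$ on the ends, and then on the whole foam.
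By the implicit function theorem, there is eventually exactly one such solution.

So the coefficient of $T^0x_p$ in the product is $1$.
There are no cochains of degree $-1$, so the product is nonzero in cohomology.
\end{proof}

We can now prove the main result of this section.

\begin{theo}
\label{rigid}
If $A$ and $B$ are structural expressions of the same arity, then $HF^{<0}(A,B)=0$ and $HF^0(A,B)\cong\Lambda$.
Every nonzero element of $HF^0(A,B)$ is an isomorphism.
\end{theo}

\begin{proof}
The first statement follows from Lemmas~\ref{adapted} and \ref{closed}.
By Lemma~\ref{product}, the two composites of nonzero elements of $HF^0(A,B)$ and $HF^0(B,A)$ are nonzero multiples of the identities.
\end{proof}

\section{A symmetric monoidal structure on \texorpdfstring{$\cF(X)$}{F(X)}}
\label{sec:monoidal}

We set $\cF(X)\coloneqq\cE(0)$.
Call an expression \emph{binary} if all its labels are $M$.
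We first normalize the isomorphisms of Theorem~\ref{rigid}.

\begin{lem}
\label{normalize}
There are nonzero classes $\kappa_{AB}\in HF^0(A,B)$, for all binary $A,B$ of the same arity, that are closed under vertical composition, horizontal composition and renumbering.
\end{lem}

\begin{proof}
Fix an isomorphism $M(O,O)\to O$ in $H^0\cF(X)$.
Applying it repeatedly, starting at the leaves, gives isomorphisms $\phi_A\colon A(O,\ldots,O)\to O$ for all binary $A$.
Inserting $O$ at all leaves is a linear functor, so it preserves isomorphisms.
By Theorem~\ref{rigid}, there is thus a unique $\kappa_{AB}$ with
\begin{align}
\label{kappa}
\phi_B\cdot\kappa_{AB}(1_O,\ldots,1_O)=\phi_A.
\end{align}
This condition is preserved by vertical composition and by renumbering.
We also have $\phi_{A\circ_iA'}=\phi_A\cdot1_A(1_O,\ldots,\phi_{A'},\ldots,1_O)$.
Together with the interchange law, this shows that $\kappa_{AB}\circ_i\kappa_{A'B'}$ satisfies \eqref{kappa}.
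\end{proof}

\begin{lem}
\label{nonunital}
The functor $M(-,-)$ underlies a nonunital commutative algebra structure on $\cF(X)$ in $\Cat$.
\end{lem}

\begin{proof}
For $n\geq2$, let $\cQ(n)\subset\cE(n)$ have the binary expressions as objects.
As morphisms, keep the cochains of negative degree and the cocycles of degree zero.
Let $\cQ(1)=\Lambda$ be a formal identity operation, and let $\cQ(0)$ be empty.
Then $\cQ$ is an operad in DG-categories, and it acts on $\cF(X)$.
Sending each $\kappa_{AB}$ to $1$ defines functors $\cQ(n)\to\Lambda$ for $n\geq1$.
They are compatible with the operad structure by Lemma~\ref{normalize}, and they are quasi-equivalences by Theorem~\ref{rigid}.

For $n\geq1$, let $\cB(n)$ be the linearization of the contractible groupoid with object set $\Sigma_n$.
Algebras over the operad $\cB$ are strictly associative symmetric monoidal DG-categories without unit.
The operad $\cP(n)\coloneqq\cQ(n)\otimes\cB(n)$ maps to both $\cQ$ and $\cB$ by quasi-equivalences.
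The symmetric groups act freely on the objects of $\cP$ and $\cB$, so $\cP\to\cB$ induces quasi-equivalences of free algebras.
We obtain a levelwise quasi-equivalence of simplicial $\cP$-algebras
\begin{align}
\on{Bar}_\bullet(\cP,\cP,\cF(X))\longrightarrow\on{Bar}_\bullet(\cB,\cP,\cF(X)).
\end{align}

The left side is split over $\cF(X)$, so its colimit in $\Cat$ is $\cF(X)$.
The right side is a simplicial nonunital commutative algebra in $\Cat$.
The tensor product on $\Cat$ is closed \cite{To}, so geometric realizations of algebras are computed on underlying objects \cite[\S3.2.3]{HA}.
This makes $\cF(X)$ a nonunital commutative algebra.
All these maps respect the binary operation $(M,\on{id})\in\cP(2)$, so the product is $M(-,-)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $\otimes$ for the product of Lemma~\ref{nonunital}, and let $U\coloneqq O\otimes-$.
By Theorem~\ref{rigid}, the expressions $M(O,1)$ and $\Delta(1)$ are isomorphic in $H^0\cE(1)$.
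So $U$ is naturally quasi-isomorphic to $\Delta(-)$, and it is an equivalence by Lemma~\ref{erase}.
Since $O\otimes O\cong O$, associativity gives $U\circ U\simeq U$.
Hence $U\simeq\on{id}$, which says that $O$ is a quasi-unit.
A nonunital commutative algebra with a quasi-unit extends, essentially uniquely, to a commutative algebra \cite[\S5.4.4]{HA}.

Part (1) follows from Theorem~\ref{operad} and Lemma~\ref{erase}.
For (2), the graph $\Gamma(M(L_1,L_2),L_3)$ is a tripod, and its three strips fold into one strip between $M$ and $L_1\times L_2\times L_3$.
For transverse complex linear data, \eqref{degree} gives degree $1$, while the folded strip gives degree $3$.
This accounts for the shift.

For (3), smooth sections avoid the nodes.
Translations by $S$, $S'$ and $S+S'$ are symplectomorphisms of $X^\circ$ that preserve $\pi$.
Together they preserve $M$, and they carry the expressions $M(O,O)$ and $O$ to $A=M(S,S')$ and $B=S+S'$.
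There is a unique grading of $S+S'$ for which they also respect all the gradings.
Use the Hamiltonian $H^1$ for the four complexes between $A$ and $B$.
Each then has two generators, of degrees $0$ and $2$, so the differentials vanish.

The proof of Lemma~\ref{product} now applies, with the translated constant solution and with any $J$ taking the required values on the seams.
Indeed, it used only the vanishing of the curvature, the index of the constant solution, and the fact that its limits are nondegenerate cocycles of lowest degree.
So $A\cong B$.
Taking $S'=-S$, with a suitable grading, shows that $S$ is invertible.

Finally, the sections span a full subcategory of $\Fuk(X)$ that contains $O$ and is closed under $\otimes$.
Its symmetric monoidal structure passes to its split-closed triangulated envelope.
\end{proof}

\begin{rem}
For a Lagrangian section $S$, the symmetry of $S\otimes S$ is a scalar whose square is $1$, so it is the identity.
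Hence the ring $\bigoplus_{k\geq0}HF^*(O,kS)$, with $kS\cong S^{\otimes k}$ and with multiplication given by $\otimes$, is commutative.
For suitably positive $S$, its part of Floer degree zero is the expected homogeneous coordinate ring of the mirror.
\fin
\end{rem}

\section{Relation to K\"ahler K3 surfaces}
\label{sec:kahler}

The Fukaya category of a K3 surface is usually studied for a K\"ahler form.
We finish by explaining which of these forms our theorem covers.
For the period map and the Torelli theorem, we refer to \cite{Huy}.

\begin{prop}
Let $Y$ be a K\"ahler K3 surface whose K\"ahler class $\zeta$ is orthogonal to a hyperbolic plane $\mathsf U\subset H^2(Y;\bZ)$.
Then $Y$ is symplectomorphic to some $(X,\on{Re}\Omega)$ as in Theorem~\ref{main}.
This holds whenever $\zeta$ is rational, and so for every projective K3 surface with its Fubini--Study form.
\end{prop}

\begin{proof}
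Consider the periods $\zeta+i\eta$, where $\eta\in\mathsf U^\perp\otimes\bR$ satisfies $\eta\cdot\zeta=0$ and $\eta^2=\zeta^2$.
They form a maximal totally real submanifold of the period domain of $\mathsf U^\perp$.
So they are not contained in a countable union of proper analytic subsets.
Outside such a union, the corresponding K3 surface has Picard lattice $\mathsf U$, and an elliptic fibration with a section and 24 nodal fibers.
Choose $X$ of this kind.
Then $\on{Re}\Omega$ is a K\"ahler form for $J_0$, in the class $\zeta$.

By the Torelli theorem, the marked K\"ahler K3 surfaces with class $\zeta$ form two connected families.
They are exchanged by the isometry that is $-1$ on $\mathsf U$ and $1$ on $\mathsf U^\perp$.
So $(X,J_0)$ and $Y$ lie in one family for suitable markings, and Moser's theorem gives the symplectomorphism.
If $\zeta$ is rational, then $\zeta^\perp\cong\mathsf U^2\oplus E_8(-1)^2\oplus\langle-2d\rangle$ for some $d$, and this contains a hyperbolic plane.
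\end{proof}

\end{document}
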